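\documentclass[reqno, a4paper, 10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\bS{\mathbb S}
\def\R{\mathbf R}
\def\cH{\mathcal H}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\title[Sobolev trace inequalities beyond balls]{Sobolev trace inequalities of all orders beyond balls: rigidity and a sphere theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from the sharp higher order Sobolev trace inequalities on balls, we study the best constant for the trace of $\dot H^s(\R^N)$ on an arbitrary closed $m$-dimensional surface. For every order and codimension, we prove that round spheres are the only rectifiable cycles of multiplicity one that minimize this constant. We also prove that the constant is attained on every closed oriented $C^1$ submanifold. If such a submanifold is connected, its deficit controls its conformal volume at the optimal rate, and a small deficit forces it to be homeomorphic to a sphere. The same results hold in the limiting case, which is a Lebedev--Milin type inequality.
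\end{abstract}

\maketitle

\section{Introduction}

This paper grew out of the work of Ng\^o, Nguyen, and Phan \cite{NNP20} on sharp Sobolev trace inequalities of higher order on the unit ball. We first recall what is known for the ball, and then ask what happens when its boundary is replaced by another surface.

The sharp trace inequality of order two is due to Escobar \cite{Esc88} and Beckner \cite{Bec93}, and that of order four to Ache and Chang \cite{AC17}. Orders six and eight are treated in \cite{NNP20}, and all orders by Yang \cite{Yan19} and Case \cite{Cas20}. Later work includes versions on Poincar\'e--Einstein manifolds \cite{FLY23} and improvements under a center of mass condition \cite{Li26}. In all of these results the boundary is a sphere or a conformal infinity.

One inequality in this family makes sense on every surface. Let $1\leqslant m<N$, $k=N-m$, and $k/2<s<N/2$. For a compact $m$-dimensional surface $\Sigma\subset\R^N$, let $C_s(\Sigma)$ be the best constant in
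\begin{equation}\label{eq:Trace}
\Big(\int_\Sigma |u|^{\frac{2m}{N-2s}}\,d\cH^m\Big)^{\frac{N-2s}m}\leqslant C_s(\Sigma)\int_{\R^N}|(-\Delta)^{s/2}u|^2\,dx,\qquad u\in C_0^\infty(\R^N).
\end{equation}
This constant is M\"obius invariant. Writing $\omega_m$ for the volume of $\bS^m$, we know from Einav and Loss \cite{EL12} that
\[
C_s(\bS^m)=\frac{\Gamma(s-\frac k2)}{(4\pi)^{k/2}\Gamma(s)}\,\frac{\Gamma(\frac N2-s)}{\Gamma(m-\frac N2+s)}\,\omega_m^{-(2s-k)/m}.
\]
For $k=1$ and $s=1,2,3,4$, the number $1/(2C_s(\bS^m))$ is the sharp constant of order $2s$ on the ball in \cite{NNP20}. The factor $2$ appears because \eqref{eq:Trace} counts the energy on both sides of $\Sigma$.

Does the sphere have the smallest constant? Do extremals exist on other surfaces? How much of the shape of $\Sigma$ does $C_s(\Sigma)$ determine? We answer the first two questions and give a quantitative answer to the third.

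By an \emph{$m$-cycle} we mean a countably $m$-rectifiable set $\Sigma$ with $0<\cH^m(\Sigma)<\infty$, together with a measurable orientation for which the associated current has no boundary. We identify sets that differ by an $\cH^m$-null set. Closed oriented $C^1$ submanifolds are cycles, and so are reduced boundaries of bounded sets of finite perimeter and positive volume. Submanifolds are always embedded.

\begin{theorem}[Sobolev trace inequality of any order]\label{thmTrace}
Let $k/2<s<N/2$. Every bounded $m$-cycle $\Sigma\subset\R^N$ satisfies
\[
C_s(\Sigma)\geqslant C_s(\bS^m),
\]
with equality if, and only if, $\Sigma$ is a round sphere. If $\Sigma$ is a closed oriented $C^1$ submanifold, then $C_s(\Sigma)$ is finite and is attained by a positive function in $\dot H^s(\R^N)$.
\end{theorem}

A suitable multiple of this extremal solves
\[
(-\Delta)^su=u^{\frac{2m}{N-2s}-1}\,\cH^m|_\Sigma\quad\text{in }\R^N .
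\]
The limiting order $s=N/2$ is best stated on $\bS^N$. Let $P_N$ be the conformally covariant operator of order $N$ on $\bS^N$, let $\overline u$ be the average of $u$ over $\bS^N$, and put
\[
A(\Sigma)=\sup_{u\in C^\infty(\bS^N)}\Big\{\log\int_\Sigma e^{u-\overline u}\,d\cH^m-\frac1{2m(N-1)!\,\omega_N}\int_{\bS^N}u\,P_Nu\Big\}.
\]
When $\Sigma$ is the equator of $\bS^2$, the identity $A(\Sigma)=\log2\pi$ is the two-sided form of the Lebedev--Milin inequality.

\begin{theorem}[Lebedev--Milin inequality]\label{thmLM}
Every $m$-cycle $\Sigma\subset\bS^N$ satisfies $A(\Sigma)\geqslant A(\bS^m)$, with equality if, and only if, $\Sigma$ is a round sphere. If $\Sigma$ is a closed oriented $C^1$ submanifold, then $A(\Sigma)$ is finite and is attained in $H^{N/2}(\bS^N)$.
\end{theorem}

From now on we identify $\R^N\cup\{\infty\}$ with $\bS^N$ by stereographic projection. We put $\lambda=N-2s\in[0,m)$ and define the \emph{deficit}
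\[
\delta_\lambda(\Sigma)=\frac1\lambda\log\frac{C_s(\Sigma)}{C_s(\bS^m)}\quad(\lambda>0),\qquad
\delta_0(\Sigma)=\frac{A(\Sigma)-A(\bS^m)}m .
\]
Following Li and Yau \cite{LY82}, the conformal volume of $\Sigma\subset\bS^N$ is $V_c(\Sigma)=\sup_\Phi\cH^m(\Phi\Sigma)$, where $\Phi$ runs over the M\"obius group. One has $V_c(\Sigma)\geqslant\omega_m$. Our main result is the following.

\begin{theorem}[Stability and sphere theorem]\label{thmSphere}
Let $0\leqslant\lambda<m<N$. There are $\delta_*>0$ and $C$, depending only on $\lambda$, $m$, and $N$, with the following properties. Let $\Sigma\subset\bS^N$ be a closed connected oriented $C^1$ submanifold of dimension $m$, and let $\delta=\delta_\lambda(\Sigma)$.
\begin{enumerate}
\item[(a)] We have
\begin{equation}\label{eq:ConfVol}
\log\frac{V_c(\Sigma)}{\omega_m}\leqslant C\delta .
\end{equation}
\item[(b)] Suppose $\delta\leqslant\delta_*$, and send any point of $\Sigma$ to infinity. Then for all $y\in\Sigma\cap\R^N$ and $r>0$ there is an oriented $m$-plane $P$ through $y$ such that
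\[
\frac1{r^m}\int_{\Sigma\cap B(y,r)}|T_x\Sigma-P|^2\,d\cH^m\leqslant C\delta,\qquad
\sup_{x\in\Sigma\cap B(y,r)}\dist(x,P)\leqslant C\sqrt\delta\,r.
\]
\item[(c)] If $\delta\leqslant\delta_*$, then $\Sigma$ is homeomorphic to $\bS^m$.
\end{enumerate}
\end{theorem}

In (b), oriented planes are identified with unit $m$-vectors. The constants do not depend on any curvature or regularity bound for $\Sigma$. The linear rate in \eqref{eq:ConfVol} is optimal; see Subsection \ref{subsec-Rate}. By (c), there is a uniform gap between the trace constant of the sphere and that of every other topological type.

Let us compare these statements with earlier work. For the one-sided problem of order two, strict comparison with the ball is the key step in Escobar's boundary Yamabe theorem \cite{Esc92}. Criteria of the form ``a strict inequality gives an extremal'' for conformally invariant integral operators are due to Han and Zhu \cite{HZ16} and Gluck and Zhu \cite{GZ19}. Okikiolu \cite{Oki09} proved an intrinsic strict inequality of logarithmic type on surfaces. For closed curves, the comparison in Theorems \ref{thmTrace} and \ref{thmLM} already follows from the chord inequality of L\"uk\H{o} \cite{Luk66}; see also \cite{ACFGH03}. Part (b) says that $\Sigma$ is a chord-arc surface with small constant in the sense of Semmes \cite{Sem91}. To our knowledge, the comparison for $m\geqslant2$ and Theorem \ref{thmSphere} are new.

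The usual proof of such a strict inequality expands a concentrating test function in terms of curvature. That method does not apply to a $C^1$ surface, and it gives no uniform gap. We prove instead a stability estimate for all cycles that are weakly close to a sphere, and then carry it across all scales and all points of $\Sigma$. Combining a spectral gap with a compactness argument is familiar from the quantitative isoperimetric inequality \cite{Fug89,BDF15}. The height function in Step 3 of Section \ref{sec-Local} comes from the $BV$ estimate of Jerrard and Soner \cite{JS02}.

We do not treat non-orientable submanifolds, nor the one-sided problem of order four or higher on a general domain. The constants $\delta_*$ and $C$ come from compactness and are not explicit.

The paper is organized as follows. Section \ref{sec-Pre} collects preliminaries, and Section \ref{sec-Local} proves the stability estimate near a round sphere. Theorems \ref{thmTrace} and \ref{thmLM} are proved in Section \ref{sec-Rigidity}, and Theorem \ref{thmSphere} in Section \ref{sec-Sphere}. A computation with spherical harmonics is left to the appendix.

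\section{Preliminaries}\label{sec-Pre}

All cycles lie in $\bS^N\subset\R^{N+1}$, and $|x-y|$ is the chordal distance. We use the normalized measure $dA=\omega_m^{-1}d\cH^m$ and write $|\cdot|$ for it. We fix the oriented great sphere $S_0=\bS^N\cap(\R^{m+1}\times\{0\})$ and denote its probability measure by $\sigma$. For the area formula and slicing we refer to \cite{Fed69}.

\subsection{The dual problem}

Let $\rho$ be a probability density on $\Sigma$, and put $\nu=\rho\,dA$. The function
\[
D_\rho(x,y)=|x-y|\,\big(\rho(x)\rho(y)\big)^{\frac1{2m}}
\]
is unchanged when $\Sigma$ and $\nu$ are moved by a M\"obius map. Define
\[
F_\lambda[\rho]=\frac1\lambda\log\iint D_\rho^{-\lambda}\,d\nu\,d\nu\quad(0<\lambda<m),\qquad
F_0[\rho]=-\iint\log D_\rho\,d\nu\,d\nu .
\]
For $\lambda=0$ we require $\Ent(\rho)=\int\rho\log\rho\,dA$ to be finite. Let $F_\lambda(\Sigma)=\sup_\rho F_\lambda[\rho]$. This is a M\"obius invariant, and it is nondecreasing in $\lambda$ by Jensen's inequality.

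For $\lambda>0$, set $p=2m/(2m-\lambda)$ and $f=\rho^{1/p}$. We find
\[
H_\lambda(\Sigma):=e^{\lambda F_\lambda(\Sigma)}=\sup_{f\geqslant0,\ \|f\|_p=1}\mathcal K_\lambda(f,f),\qquad
\mathcal K_\lambda(f,g)=\iint\frac{f(x)g(y)}{|x-y|^\lambda}\,dA\,dA .
\]
The Green function of $(-\Delta)^s$ is a multiple of $|x-y|^{-\lambda}$. By duality, $C_s(\Sigma)=c\,H_\lambda(\Sigma)$ with $c=c(m,N,s)$.

Next, the Green function of $P_N$ is $\gamma_N\log(1/|x-y|)$ plus a constant, where $\gamma_N=2/((N-1)!\,\omega_N)$. In the definition of $A(\Sigma)$, insert
\[
\log\int_\Sigma e^u\,dA=\sup_\rho\Big(\int_\Sigma u\,d\nu-\Ent(\rho)\Big)
\]
and maximize in $u$ first. This gives $A(\Sigma)=mF_0(\Sigma)+c(m,N)$. In both cases, therefore,
\begin{equation}\label{eq:Deficit}
\delta_\lambda(\Sigma)=F_\lambda(\Sigma)-F_\lambda(S_0).
\end{equation}
Moreover, the Green potential of a maximizing measure ($f\,dA$ if $\lambda>0$, and $\nu$ if $\lambda=0$) is, up to a constant factor, an extremal in Theorem \ref{thmTrace} or \ref{thmLM}.

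We use the sharp Hardy--Littlewood--Sobolev inequality \cite{Lie83} and its logarithmic form \cite{CL92,Bec93}. They say that
\[
F_\lambda(S_0)=F_\lambda[1]\qquad(0\leqslant\lambda<m).
\]

\subsection{The excess}

Let $\mathcal G$ be the compact manifold of oriented $m$-planes tangent to $\bS^N$, with an $O(N+1)$-invariant metric. An oriented round $m$-sphere $S$ lifts to a submanifold $\widehat S\subset\mathcal G$. Define
\[
E(\Sigma,S)=\int_\Sigma\dist\big((x,T_x\Sigma),\widehat S\big)^2\,dA,
\]
and let $d(S,S')$ be the Hausdorff distance between $\widehat S$ and $\widehat{S'}$. Then
\begin{equation}\label{eq:Triangle}
E(\Sigma,S')\leqslant2E(\Sigma,S)+2d(S,S')^2|\Sigma|.
\end{equation}
The M\"obius group acts smoothly on $\mathcal G$. Hence, for $\Phi$ in a compact set,
\begin{equation}\label{eq:Quasi}
C^{-1}E(\Sigma,S)\leqslant E(\Phi\Sigma,\Phi S)\leqslant CE(\Sigma,S),
\end{equation}
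and $C\to1$ as $\Phi\to\mathrm{id}$. We call a cycle \emph{$\eta$-close} if
\[
E(\Sigma,S_0)\leqslant\eta\quad\text{and}\quad\tfrac12\leqslant|\Sigma|\leqslant\tfrac32 .
\]

Write $x=(x',x'')\in\R^{m+1}\times\R^k$. Where $x'\neq0$, put
\[
\omega=\frac{x'}{|x'|}\in S_0,\qquad z=\frac{x''}{|x'|}\in\R^k,\qquad \varpi=\frac1{|x'|}=\sqrt{1+|z|^2}.
\]
The set $\{x'=0\}$ is regarded as $\{|z|=\infty\}$. The round metric multiplied by $\varpi^2$ is the product metric
\[
g_{S_0}+|dz|^2-\frac{(z\cdot dz)^2}{1+|z|^2}
\]
of the sphere and hyperbolic space. For two points $x_1,x_2$,
\begin{equation}\label{eq:Chord}
\varpi_1\varpi_2|x_1-x_2|^2=|\omega_1-\omega_2|^2+|z_1-z_2|^2-(\varpi_1-\varpi_2)^2 .
\end{equation}
On $\Sigma$, let $d\widetilde A=\varpi^mdA$, and define the signed Jacobian $J\in[-1,1]$ by $\omega^*d\sigma=J\,d\widetilde A$. In the product metric, $2(1-J)$ is the squared distance between the unit tangent $m$-vector and the horizontal one. Consequently
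\begin{equation}\label{eq:Comparable}
\dist\big((x,T_x\Sigma),\widehat S_0\big)^2\asymp|z|^2+1-J\qquad\text{on }\{|z|\leqslant1\}.
\end{equation}

The spheres near $S_0$ are the sets $\{x''=Lx'+b\}$, with $L$ linear and $(L,b)$ small. Such a sphere $S$ is a graph $z=u_S(\omega)$, where $u_S$ depends smoothly on $(L,b)$ and
\begin{equation}\label{eq:Graph}
u_S(\omega)=L\omega+b+O\big(|(L,b)|^3\big)\quad\text{in }C^1(S_0).
\end{equation}

\begin{lemma}\label{lem:Cover}
Let $0<h\leqslant1/3$. There are $\eta_h>0$ and $C_h$ with the following property. If $\Sigma$ is $\eta_h$-close and $\eps=E(\Sigma,S_0)$, then for some $t\in[h,2h]$ the set $\Sigma'=\Sigma\cap\{|z|<t\}$ has a degree function
\[
n(\omega)=\sum_{x\in\Sigma',\ \omega(x)=\omega}\operatorname{sign}J(x)
\qquad\text{with}\qquad\int|n-1|\,d\sigma\leqslant C_h\eps^{1+1/m}.
\]
\end{lemma}

\begin{proof}
We have $|\Sigma\cap\{|z|\geqslant h\}|\leqslant C_h\eps$. By slicing, we can choose $t$ so that the boundary of the current $\Sigma'$ has mass at most $C_h\eps$. Projecting to $S_0$ shows that $n$ is an integer-valued $BV$ function with $|Dn|(S_0)\leqslant C_h\eps$.

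If $m=1$ and $\eps$ is small, then $n$ is a constant $n_0$. If $m\geqslant2$, let $n_0$ be an integer median of $n$. The Sobolev--Poincar\'e inequality gives
\[
\int|n-n_0|\,d\sigma\leqslant\int|n-n_0|^{\frac m{m-1}}\,d\sigma\leqslant C_h\eps^{\frac m{m-1}} .
\]
By \eqref{eq:Comparable}, $\int n\,d\sigma=\int_{\Sigma'}J\,d\widetilde A=|\Sigma|+O(\eps)$. Hence $n_0=1$.
\end{proof}

Take $h=1/3$ and let $f\in C^2(\bS^N)$. On $\Sigma'$ we expand $f$ in $z$ and use $dA=(J+O(|z|^2+1-J))\,d\widetilde A$. This gives, for $\eta_{1/3}$-close cycles,
\begin{equation}\label{eq:Weak}
\Big|\int_\Sigma f\,dA-\int_{S_0}f\,d\sigma\Big|\leqslant C\|f\|_{C^2}\,\eps+C\|\nabla f\|_\infty\sqrt\eps .
\end{equation}
In particular, $\big||\Sigma|-1\big|\leqslant C\eps$.

\begin{lemma}\label{lem:TwoSpheres}
There are $\eta_1>0$ and $C$ such that, if $\Sigma$ is $\eta_1$-close and $E(\Sigma,S),E(\Sigma,S')\leqslant\eta_1$, then
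\[
d(S,S')^2\leqslant C\big(E(\Sigma,S)+E(\Sigma,S')\big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:Cover} with $h=1/3$ and let $W=\{n=1\}$. Then $\sigma(W)\geqslant1-C\eta_1$, and $\Sigma'$ has a point over almost every $\omega\in W$. By the area formula,
\[
\int_W\dist\big((\omega,T_\omega S_0),\widehat S\big)^2d\sigma\leqslant C\eta_1 .
\]
A sequence of round spheres subconverges to a round sphere or a point. Therefore $S$, and likewise $S'$, is as close to $S_0$ as we wish when $\eta_1$ is small.

For $x\in\Sigma'$ we then have $|z-u_S(\omega)|\leqslant C\dist(x,S)$, and the same holds for $S'$. Thus
\[
\int_W|u_S-u_{S'}|^2d\sigma\leqslant C\big(E(\Sigma,S)+E(\Sigma,S')\big).
\]
The function $u_S-u_{S'}$ differs from $(L-L')\omega+b-b'$ by a small multiple of $|(L-L',b-b')|$. Since $W$ has almost full measure, the left side is at least $c\,|(L-L',b-b')|^2\geqslant c'\,d(S,S')^2$.
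\end{proof}

\subsection{A quadratic form}

Let $\pi_\lambda$ be the probability measure on $S_0\times S_0$ proportional to $|\omega-\omega'|^{-\lambda}d\sigma\,d\sigma$. For $u\in H^1(S_0,\R^k)$, define
\[
Q(u)=\frac1m\int|\nabla u|^2d\sigma-\iint\frac{|u(\omega)-u(\omega')|^2}{|\omega-\omega'|^2}\,d\pi_\lambda .
\]

\begin{lemma}\label{lem:Gap}
Let $\ell$ be the $L^2$ projection of $u$ onto the affine functions of $\omega$. Then $Q(u)\geqslant c\,\|u-\ell\|_{H^1}^2$, where $c=c(m,\lambda)>0$.
\end{lemma}

The proof is in Appendix \ref{apd-Gap}.

\section{Sobolev trace inequality near a round sphere}\label{sec-Local}

All three theorems rest on the next result. It requires no regularity of $\Sigma$, and it does not assume that $\Sigma$ is a graph.

\begin{proposition}\label{propLocal}
Let $0\leqslant\lambda<m$. There are $\eta_0>0$ and $C$ such that, for every $\eta_0$-close cycle $\Sigma$, some oriented round sphere $S$ satisfies
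\[
d(S,S_0)^2\leqslant CE(\S_0\hspace{-1.15em}\phantom{S_0}\Sigma,S_0)\qquad\text{and}\qquad E(\Sigma,S)\leqslant C\delta_\lambda(\Sigma).
\]
\end{proposition}

The proof takes five steps.

\medskip\noindent\textbf{Step 1}. We reduce the claim to a statement about sequences. Let $S$ minimize $E(\Sigma,\cdot)$ over a fixed compact neighborhood of $S_0$. Lemma \ref{lem:TwoSpheres} gives $d(S,S_0)^2\leqslant CE(\Sigma,S_0)$.

If $E(\Sigma,S)=0$, then $\Sigma=S$ by the constancy theorem, and there is nothing to prove. Otherwise, move $S$ to $S_0$ by a M\"obius map close to the identity and use \eqref{eq:Quasi}. If the proposition fails, we obtain cycles $\Sigma_j$ such that
\begin{equation}\label{eq:Contra}
0<\eps_j:=E(\Sigma_j,S_0)\to0,\qquad|\Sigma_j|\to1,\qquad\limsup_j\frac{\delta_\lambda(\Sigma_j)}{\eps_j}\leqslant0,
\end{equation}
and
\begin{equation}\label{eq:Minimal}
\eps_j\leqslant2E(\Sigma_j,S')\quad\text{for all $S'$ in a fixed neighborhood of $S_0$}.
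\end{equation}

We drop the index $j$. We will fix a small $\theta>0$ and then a small $h\in(0,\theta]$. The constants $C$ and $c$ are independent of $\theta$, $h$, and $j$. The constants $C_h$ and the terms $O(\eps)$ and $o(\eps)$ may depend on $\theta$ and $h$.

\medskip\noindent\textbf{Step 2}. We separate a graph from the rest of $\Sigma$. Take $\Sigma'$ and $n$ from Lemma \ref{lem:Cover}, and let $B=\Sigma\setminus\Sigma'$.

Let $G$ be the set of $\omega\in S_0$ over which $\Sigma\cap\{|z|<3h\}$ has exactly one point, this point lies in $\Sigma'$, and $1-J\leqslant\theta^2$ there. Let $\Sigma_G$ be the set of these points, and put
\[
Z=S_0\setminus G,\qquad R=\Sigma\setminus\Sigma_G,\qquad
\Gamma=\int_{\Sigma'\setminus\Sigma_G}(1-J)\,d\widetilde A+|B| .
\]
Clearly $\Gamma\leqslant C_h\eps$. We claim that
\begin{equation}\label{eq:Rest}
|R|+\sigma(Z)\leqslant C\theta^{-2}\Gamma+o(\eps),\qquad
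\int_R\dist\big((x,T_x\Sigma),\widehat S_0\big)^2dA\leqslant C\Gamma+o(\eps).
\end{equation}

Split $\Sigma'\setminus\Sigma_G$ into $R_1=\{1-J>\theta^2\}$ and its complement $R_2$. Then $\widetilde A(R_1)\leqslant\theta^{-2}\Gamma$.

Let $n_\pm(\omega)$ count the points of $\Sigma'$ over $\omega$ with $\pm J>0$. Then $n=n_+-n_-$ and $\int n_-\,d\sigma\leqslant\Gamma$. For almost every $\omega$ in the projection of $R_2$, one of the following holds.
\begin{itemize}
\item We have $n\neq1$, and then $n_+\leqslant2|n-1|+n_-$.
\item We have $n=1$ and $n_-\geqslant1$, and then $n_+\leqslant2n_-$.
\item We have $n_+=1$ and $n_-=0$, and then $B\cap\{|z|<3h\}$ has a point over $\omega$.
\end{itemize}
Since $J\geqslant1/2$ on $R_2$, it follows that $\widetilde A(R_2)\leqslant C\Gamma+o(\eps)$. Up to a null set, $Z$ is covered by $\{n\neq1\}$ and the projection of $R_1\cup R_2$. This proves the first bound in \eqref{eq:Rest}.

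For the second bound, use \eqref{eq:Comparable} and $h\leqslant\theta$ on $R_1$. On $R_2\cup B$, use that the integrand is bounded.

\medskip\noindent\textbf{Step 3}. We construct a height function and pass to a limit. Choose a smooth map $\zeta:\R^k\to\R^k$, supported in $\{|z|<3h\}$, with $\zeta(z)=z$ for $|z|\leqslant2h$ and $|\nabla\zeta|\leqslant C$. Define
\[
\psi(\omega)=\sum_{x\in\Sigma,\ \omega(x)=\omega}\operatorname{sign}J(x)\,\zeta(z(x)).
\]
Over $\omega\in G$, the tangent plane of $\Sigma_G$ is the graph of a linear map $a(\omega):T_\omega S_0\to\R^k$. Put $a=0$ on $Z$. Then $|a|\leqslant C\theta$ and $\|a\|_2^2\leqslant C\eps$.

Since $\Sigma$ has no boundary, every smooth $(m-1)$-form $\alpha$ on $S_0$ satisfies
\[
\int_{S_0}\psi\,d\alpha=\int_\Sigma\zeta\,\omega^*d\alpha=-\int_\Sigma d\zeta\wedge\omega^*\alpha .
\]
Splitting the last integral over $\Sigma_G$ and $R$ gives
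\begin{equation}\label{eq:BV}
D\psi=a\,\sigma+\beta,\qquad|\beta|(S_0)\leqslant C|R|\leqslant C_h\eps .
\end{equation}
Let $\varphi$ be the nearest point projection of $\psi$ onto $\{|z|\leqslant2h\}$. On $G$, both $\varphi$ and $\psi$ equal the height $z$ of $\Sigma_G$. By \eqref{eq:Rest},
\begin{equation}\label{eq:Phi}
|D\varphi|\leqslant|a|\sigma+|\beta|,\qquad\|\varphi\|_2^2\leqslant C_h\eps,\qquad\|\varphi-\psi\|_1\leqslant C_h\eps .
\end{equation}

Write $[\varphi]=|\varphi(\omega)-\varphi(\omega')|$ and $\Psi(t)=\log(1+t^2)$. Let $\langle\cdot\rangle_r$ be the average over pairs with $|\omega-\omega'|=r$. We claim that, for $0<r<2$,
\begin{equation}\label{eq:Pairs}
\big\langle\Psi([\varphi]/r)\big\rangle_r\leqslant C_h\eps,\qquad\big\langle[\varphi]^2\big\rangle_r\leqslant C_h\,r\eps .
\end{equation}
By convolution over rotations and Fatou's lemma, we may assume that $\varphi$, $|a|$, and $|\beta|$ are smooth functions. Integrating along the shortest arc from $\omega$ to $\omega'$ gives $[\varphi]\leqslant r(X+Y)$. By rotation invariance,
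\[
\langle X^2\rangle_r\leqslant C\|a\|_2^2,\qquad\langle Y\rangle_r\leqslant C|\beta|(S_0).
\]
Now $\Psi(X+Y)\leqslant2X^2+2Y$. Since $[\varphi]\leqslant4h$, we also have $[\varphi]^2\leqslant4r^2X^2+8hrY$. This proves \eqref{eq:Pairs}.

By the second bound in \eqref{eq:Pairs}, the functions $\varphi/\sqrt\eps$ are uniformly approximated in $L^2$ by their averages over small caps. They therefore form a precompact family in $L^2$. By \eqref{eq:BV} and \eqref{eq:Phi}, there is $u\in H^1(S_0,\R^k)$ such that, along a subsequence,
\[
\varphi/\sqrt\eps\to u\ \text{ in }L^2,\qquad a/\sqrt\eps\rightharpoonup\nabla u\ \text{ weakly in }L^2 .
\]
We may also assume that the limits
\[
e_1=\lim\frac{\|a\|_2^2}\eps-\|\nabla u\|_2^2\geqslant0,\qquad e_2=\lim\frac\Gamma\eps\geqslant0
\]
exist. Finally, put
\[
\Lambda=\frac12\iint\Psi\Big(\frac{[\varphi]}{|\omega-\omega'|}\Big)\,d\pi_\lambda=O(\eps).
\]
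By \eqref{eq:Pairs}, pairs at distance less than $r_0$ contribute at most $C_h\eps\,\pi_\lambda\{|\omega-\omega'|<r_0\}$. On the other pairs we use $\Psi(t)\leqslant t^2$ and the strong convergence. Letting $r_0\to0$, we obtain
\begin{equation}\label{eq:Loss}
\limsup\frac\Lambda\eps\leqslant\frac12\iint\frac{[u]^2}{|\omega-\omega'|^2}\,d\pi_\lambda .
\end{equation}

\medskip\noindent\textbf{Step 4}. We choose a test density. Let $K(r)=r^{-\lambda}$ if $\lambda>0$, and $K(r)=\log(4/r)$ if $\lambda=0$. Put
\[
I_0=\iint K(|\omega-\omega'|)\,d\sigma\,d\sigma>0,
\]
and fix $\tau\in(0,1)$ with $K(2\sqrt{2\tau})\geqslant I_0$. Let $w=\varpi$ on $\Sigma'$ and $w=\tau$ on $B$, and define
\[
\mu=w^mdA,\qquad M=\mu(\Sigma),\qquad d_w(x,y)=|x-y|\sqrt{w(x)w(y)} .
\]
Since $w\leqslant2$, we have $K(d_w)\geqslant0$. Let $I=M^{-2}\iint K(d_w)\,d\mu\,d\mu$. Testing \eqref{eq:Deficit} with $\rho=w^m/M$ gives
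\begin{equation}\label{eq:Test}
\delta_\lambda(\Sigma)\geqslant\frac1m\log M+
\begin{cases}\lambda^{-1}\log(I/I_0)&\text{if }\lambda>0,\\ I-I_0&\text{if }\lambda=0.\end{cases}
\end{equation}
Because $\int_{\Sigma'}J\,d\widetilde A=\int n\,d\sigma=1+o(\eps)$, we have
\begin{equation}\label{eq:Mass}
M-1=\int_{\Sigma'}(1-J)\,d\widetilde A+\tau^m|B|+o(\eps)=O(\eps).
\end{equation}

Let $\mu_0=J\,d\widetilde A|_{\Sigma_G}$ be the lift of $\sigma|_G$. Then $\mu_1=\mu-\mu_0$ is a nonnegative measure, and its mass is $M_1=M-1+\sigma(Z)$.

If $x\in\Sigma'$, then \eqref{eq:Chord} shows that
\[
\int K(d_w(x,y))\,d\mu_0(y)\geqslant\int_GK\big(\sqrt{|\omega(x)-\omega'|^2+16h^2}\big)\,d\sigma(\omega').
\]
If $x\in B$, the left side is at least $I_0\sigma(G)$, by the choice of $\tau$. Since $\sigma(Z)\to0$, there is $\kappa=\kappa(h)>0$, tending to $0$ with $h$, such that for large $j$
\[
\int K(d_w(x,y))\,d\mu_0(y)\geqslant(1-\kappa)I_0\qquad\text{for all }x\in\Sigma .
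\]

For two points of $\Sigma_G$ we have $d_w^2\leqslant|\omega-\omega'|^2+[\varphi]^2$. Using $1-(1+t^2)^{-\lambda/2}\leqslant\frac\lambda2\Psi(t)$, we get
\[
\iint K(d_w)\,d\mu_0\,d\mu_0\geqslant I_0\big(1-2\sigma(Z)\big)-c_\lambda\Lambda,
\]
where $c_\lambda=\lambda I_0$ for $\lambda>0$ and $c_0=1$. Dropping the nonnegative self-interaction of $\mu_1$, we arrive at
\begin{align*}
M^2I&\geqslant I_0\big(1-2\sigma(Z)+2(1-\kappa)M_1\big)-c_\lambda\Lambda\\
&=I_0\big(1+2(M-1)-2\kappa M_1\big)-c_\lambda\Lambda .
\end{align*}
Hence \eqref{eq:Test} yields
\begin{equation}\label{eq:Gain}
\delta_\lambda(\Sigma)\geqslant\frac{M-1}m-\Lambda-C\kappa M_1+o(\eps).
\end{equation}

On $\Sigma_G$ we have $(1-J)\,d\widetilde A=(J^{-1}-1)\,d\sigma$, and
\[
J^{-1}-1\geqslant\sqrt{1+\frac{|a|^2}{1+4h^2}}-1\geqslant\Big(\frac12-C\theta^2\Big)|a|^2 .
\]
From \eqref{eq:Mass} and \eqref{eq:Rest} we therefore obtain
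\[
M-1\geqslant\tfrac12\|a\|_2^2+\tau^m\Gamma-C\theta^2\eps+o(\eps),\qquad
M_1\leqslant C\eps+C\theta^{-2}\Gamma+o(\eps).
\]
Now choose $h$ so small that $\kappa\leqslant\theta^2$ and that the term $C\kappa\theta^{-2}\Gamma$ in \eqref{eq:Gain} is at most $\tau^m\Gamma/(2m)$. Then
\[
\delta_\lambda(\Sigma)\geqslant\frac1{2m}\|a\|_2^2-\Lambda+\frac{\tau^m}{2m}\Gamma-C\theta^2\eps+o(\eps).
\]
Divide by $\eps$, and use \eqref{eq:Contra} and \eqref{eq:Loss}. This gives $e_1+Q(u)+e_2\leqslant C\theta^2$. By Lemma \ref{lem:Gap},
\begin{equation}\label{eq:Small}
e_1+e_2+\|u-\ell\|_{H^1}^2\leqslant C\theta^2 ,
\end{equation}
where $\ell(\omega)=L\omega+b$ is the affine part of $u$.

\medskip\noindent\textbf{Step 5}. We find a better sphere. Let $S'$ have parameters $\sqrt\eps\,(L,b)$. Since $d(S',S_0)^2|R|=O(\eps^2)$, it follows from \eqref{eq:Rest} that $R$ contributes at most $C\Gamma+o(\eps)$ to $E(\Sigma,S')$. By \eqref{eq:Graph}, the set $\Sigma_G$ contributes at most
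\[
C\int\big(|\varphi-\sqrt\eps\,\ell|^2+|a-\sqrt\eps\,\nabla\ell|^2\big)\,d\sigma+o(\eps).
\]
Together with \eqref{eq:Minimal} and \eqref{eq:Small}, this gives
\[
\frac12\leqslant\limsup\frac{E(\Sigma,S')}\eps\leqslant C\big(e_1+e_2+\|u-\ell\|_{H^1}^2\big)\leqslant C\theta^2 .
\]
For small $\theta$ this is a contradiction, and Proposition \ref{propLocal} is proved. \qed

\section{Rigidity and extremals: Proof of Theorems \ref{thmTrace} and \ref{thmLM}}\label{sec-Rigidity}

\subsection{Comparison with the sphere}

Let $\Sigma$ be a cycle. Choose a point $x_0$ at which $\Sigma$ has an approximate tangent plane of density one, and which is a Lebesgue point of the orientation. Then $|\Sigma\cap B(x_0,t)|\leqslant Ct^m$ for all $t>0$, with $C$ depending on $\Sigma$ and $x_0$.

Let $\Phi_r$ be dilation by $1/r$ in stereographic coordinates centered at $x_0$. For $r\leqslant1$, its conformal factor is comparable to $r/(r^2+|x-x_0|^2)$. Hence, for $T\geqslant1$,
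\begin{equation}\label{eq:Tail}
\big|\Phi_r\big(\Sigma\setminus B(x_0,Tr)\big)\big|\leqslant CT^{-m}.
\end{equation}
The remaining part converges to the tangent plane as $r\to0$. After a rotation, we get $E(\Phi_r\Sigma,S_0)\to0$ and $|\Phi_r\Sigma|\to1$.

For small $r$, Proposition \ref{propLocal} and M\"obius invariance give a sphere $S$ with
\[
0\leqslant E(\Phi_r\Sigma,S)\leqslant C\delta_\lambda(\Sigma).
\]
So $\delta_\lambda(\Sigma)\geqslant0$. If equality holds, then $\Phi_r\Sigma\subset S$, and $\Phi_r\Sigma=S$ by the constancy theorem. Conversely, round spheres have zero deficit. This proves the first assertion of both theorems.

\subsection{Extremals for the Sobolev trace inequality}\label{subsec-Extremal}

Let $\Sigma$ be a closed oriented $C^1$ submanifold. Bi-Lipschitz charts and the Euclidean Hardy--Littlewood--Sobolev inequality show that $\mathcal K_\lambda$ is bounded on $L^p\times L^p$. Thus $F_\lambda(\Sigma)<\infty$ for $\lambda>0$, and hence also for $\lambda=0$. Extremals exist on round spheres, so we may assume $\delta_\lambda(\Sigma)>0$.

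Let $0<\lambda<m$. We first show that, if $g_j\geqslant0$ is bounded in $L^p$ and $\|g_j\|_1\to0$, then
\begin{equation}\label{eq:Local}
\mathcal K_\lambda(g_j,g_j)\leqslant H_\lambda(S_0)\|g_j\|_p^2+o(1).
\end{equation}
Given $\eta>0$, choose finitely many Lipschitz functions $\chi_i\geqslant0$ with $\sum\chi_i^2=1$. Take their supports in almost isometric charts, so that
\[
\mathcal K_\lambda(\chi_ig,\chi_ig)\leqslant(1+\eta)H_\lambda(S_0)\|\chi_ig\|_p^2 .
\]
Since $p<2$, the reverse Minkowski inequality gives $\sum\|\chi_ig\|_p^2\leqslant\|g\|_p^2$. The kernel left over is
\[
\frac12\sum_i\frac{(\chi_i(x)-\chi_i(y))^2}{|x-y|^\lambda}\leqslant\frac\eta{|x-y|^\lambda}+C_\eta .
\]
Letting $j\to\infty$ and then $\eta\to0$ proves \eqref{eq:Local}.

Now let $\rho_j$ be any sequence of probability densities. By the subsequence splitting lemma in $L^1$, we may write $\rho_j=\rho_j'+\rho_j''$ with disjoint supports. Here $\rho_j'$ is uniformly integrable, $\int\rho_j'\,dA\to\alpha\in[0,1]$, and $|\{\rho_j''>0\}|\to0$.

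The functions $(\rho_j')^{1/p}$ are uniformly approximated in $L^p$ by uniformly bounded functions, whose potentials are bounded. Also $(\rho_j'')^{1/p}\to0$ in $L^1$. The interaction of the two parts therefore tends to zero. By \eqref{eq:Local}, for every $0<\lambda<m$,
\begin{equation}\label{eq:Split}
\limsup_j e^{\lambda F_\lambda[\rho_j]}\leqslant\alpha^{2-\lambda/m}H_\lambda(\Sigma)+(1-\alpha)^{2-\lambda/m}H_\lambda(S_0).
\end{equation}

Suppose $\rho_j$ is a maximizing sequence for $F_\lambda$. Since $2-\lambda/m>1$ and $H_\lambda(S_0)<H_\lambda(\Sigma)$, we must have $\alpha=1$. So $\rho_j$ is uniformly integrable.

Let $f$ be a weak $L^p$ limit of $f_j=\rho_j^{1/p}$. The same truncation shows that small neighborhoods of the diagonal contribute uniformly little to $\mathcal K_\lambda(f_j,f_j)$. Hence $\mathcal K_\lambda(f,f)=H_\lambda(\Sigma)$. As $\|f\|_p\leqslant1$, the function $f$ is a maximizer, and its Riesz potential is the required positive extremal. This completes the proof of Theorem \ref{thmTrace}.

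\subsection{Extremals for the Lebedev--Milin inequality}

Let $\rho_j$ be a maximizing sequence for $F_0$. Since $F_0[\rho_j]\leqslant F_\lambda[\rho_j]$, the left side of \eqref{eq:Split} is at least $e^{\lambda F_0(\Sigma)}$. Letting $\lambda\to0$ gives $1\leqslant\alpha^2+(1-\alpha)^2$, so $\alpha\in\{0,1\}$.

If $\alpha=0$, then $F_0(\Sigma)\leqslant F_\lambda(S_0)$ for all $\lambda>0$. The right side tends to $F_0(S_0)$, which contradicts $\delta_0(\Sigma)>0$. Thus $\rho_j$ is again uniformly integrable.

Put $W(\rho)=\iint\log(2/|x-y|)\,\rho(x)\rho(y)\,dA\,dA$, so that
\[
F_0[\rho]=W(\rho)-\tfrac1m\Ent(\rho)-\log2 .
\]
Fix $T\geqslant1$ such that the mass $b_j$ of $\rho_j1_{\{\rho_j>T\}}$ is at most $1/2$. Apply $F_0(\Sigma)<\infty$ to this part, normalized. The other part has bounded potential. We obtain
\[
W(\rho_j)\leqslant C_T+\frac{b_j}m\int_{\{\rho_j>T\}}\rho_j\log\rho_j\,dA\leqslant C_T'+\frac1{2m}\Ent(\rho_j).
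\]
So the entropies are bounded. The kernel raised to the power $m/2$ is integrable, and the entropy inequality gives
\[
\int\log\frac2{|x-y|}\,\rho_j(y)\,dA(y)\leqslant\frac2m\Big(\Ent(\rho_j)+\log\int\Big(\frac2{|x-y|}\Big)^{m/2}dA(y)\Big)\leqslant C .
\]
Together with uniform integrability, this shows that small neighborhoods of the diagonal contribute uniformly little to $W(\rho_j)$.

If $\rho$ is a weak $L^1$ limit of $\rho_j$, then $W(\rho_j)\to W(\rho)$ and $\Ent(\rho)\leqslant\liminf\Ent(\rho_j)$. Hence $\rho$ is a maximizer. This completes the proof of Theorem \ref{thmLM}.

\section{The sphere theorem: Proof of Theorem \ref{thmSphere}}\label{sec-Sphere}

\subsection{Flatness at every scale}

Send a point of $\Sigma$ to infinity. The set $\Sigma^\circ=\Sigma\cap\R^N$ is closed, connected, and unbounded. Let $\mathcal S:\R^N\cup\{\infty\}\to\bS^N$ be the inverse stereographic projection, and put
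\[
\Phi_{y,r}(x)=\mathcal S\Big(\frac{x-y}r\Big),\qquad
E_{y,r}(S)=E(\Phi_{y,r}\Sigma,\Phi_{y,r}S),\qquad v(y,r)=|\Phi_{y,r}\Sigma| .
\]
We regard planes as spheres through $\infty$. Planes through $y$ correspond under $\Phi_{y,r}$ to great spheres through both poles. After a rotation, the results of Sections \ref{sec-Pre} and \ref{sec-Local} apply to them. For $y\in\Sigma^\circ$, define
\[
g(y,r)=\min_{P\ni y}E_{y,r}(P)+|v(y,r)-1|,\qquad g^*(y)=\sup_{r>0}g(y,r),
\]
where $P$ runs over oriented $m$-planes. Let $P(y,r)$ be a minimizer. We prove in three steps that, if $\delta\leqslant\delta_*$, then
\begin{equation}\label{eq:AllScales}
g(y,r)\leqslant C\delta\qquad\text{for all }y\in\Sigma^\circ\text{ and }r>0 .
\end{equation}

\medskip\noindent\textbf{Step 1}. We show that $g(y_j,r_j)\to0$ whenever $(y_j,r_j)$ leaves every compact subset of $\Sigma^\circ\times(0,\infty)$.

The maps $\Phi_j=\Phi_{y_j,r_j}$ leave every compact set of M\"obius maps, and $\Phi_j\Sigma$ contains both poles. Choose other stereographic coordinates, in which $\Sigma$ is a compact subset of $\R^N$. In these coordinates,
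\[
\Phi_j=O_j\circ\mathcal S\big((\,\cdot-x_j)/t_j\big),\qquad O_j\in O(N+1).
\]
Since $\Phi_j\Sigma$ has diameter $2$, both $t_j$ and $\dist(x_j,\Sigma)/t_j$ are bounded. Hence $t_j\to0$.

Along a subsequence, $O_j$ converges, and $(\Sigma-x_j)/t_j$ converges locally in $C^1$ to an affine plane. The tails are controlled as in \eqref{eq:Tail}. So there is a round sphere $S$ such that $\Phi_j\Sigma\to S$ in Hausdorff distance, $E(\Phi_j\Sigma,S)\to0$, and $|\Phi_j\Sigma|\to|S|$. This sphere contains both poles, and the claim follows.

Since $g$ is continuous, it follows that $g^*$ is continuous and that $g^*(y)\to0$ as $y\to\infty$.

\medskip\noindent\textbf{Step 2}. We show that there are $\eta_2>0$ and $C_2$, independent of $\Sigma$, such that for small $\delta$
\begin{equation}\label{eq:Improve}
g^*(y)\leqslant\eta_2\quad\Longrightarrow\quad g^*(y)\leqslant C_2\delta .
\end{equation}

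Assume $y=0$. For each $r$, Proposition \ref{propLocal} gives a sphere $S_r$ with
\[
E_{0,r}(S_r)\leqslant C\delta,\qquad d\big(\Phi_{0,r}S_r,\Phi_{0,r}P(0,r)\big)\leqslant C\sqrt{\eta_2}.
\]
By \eqref{eq:Quasi}, we also have $E_{0,r}(S_{2r})\leqslant C\delta$. Lemma \ref{lem:TwoSpheres} then yields
\begin{equation}\label{eq:Coherent}
d(\Phi_{0,r}S_r,\Phi_{0,r}S_{2r})\leqslant C\sqrt\delta .
\end{equation}

Put $p_r=\inf_{S_r}|x|$ and $q_r=\inf_{S_r}|x|^{-1}$. The chordal distances from the two poles to $\Phi_{0,r}S_r$ are the values of $2t/\sqrt{1+t^2}$ at $t=p_r/r$ and at $t=rq_r$. For small $\eta_2$, it follows that $p_r\leqslant r$ and $q_r\leqslant1/r$ for all $r$. By \eqref{eq:Coherent},
\[
|p_{2r}-p_r|\leqslant C\sqrt\delta\,r,\qquad|q_{2r}-q_r|\leqslant C\sqrt\delta/r .
\]
Sum the first bound over smaller dyadic scales and the second over larger ones. We get
\[
p_r\leqslant C\sqrt\delta\,r,\qquad q_r\leqslant C\sqrt\delta/r .
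\]
So $\Phi_{0,r}S_r$ passes within $C\sqrt\delta$ of both poles. A M\"obius map within $C\sqrt\delta$ of the identity moves it to a sphere through both poles, that is, to the image of a plane $P\ni0$.

By \eqref{eq:Triangle}, $E_{0,r}(P)\leqslant C\delta$. By \eqref{eq:Weak}, $|v(0,r)-1|\leqslant C\delta$. This proves \eqref{eq:Improve}.

\medskip\noindent\textbf{Step 3}. Choose $\delta_*$ so that $C_2\delta_*<\eta_2$. The continuous function $g^*$ on the connected set $\Sigma^\circ$ takes arbitrarily small values, and it omits the interval $(C_2\delta,\eta_2]$. Hence $g^*\leqslant C_2\delta$ everywhere, which is \eqref{eq:AllScales}.

\medskip

Part (b) now follows with $P=P(y,r)$. The integral bound is contained in \eqref{eq:AllScales}. For the distance bound, let $x\in\Sigma\cap B(y,r)$. By \eqref{eq:AllScales} and \eqref{eq:Quasi}, $E_{y,r}(P(x,r))\leqslant C\delta$. By Lemma \ref{lem:TwoSpheres}, the images of $P(x,r)$ and $P(y,r)$ under $\Phi_{y,r}$ are within $C\sqrt\delta$ of each other. Since $x\in P(x,r)$, we get $\dist(x,P(y,r))\leqslant C\sqrt\delta\,r$.

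\subsection{The topology of $\Sigma$}

Suppose a ball of radius $t\leqslant1$ centered on $\Phi_{y,r}P(y,r)$ misses $\Phi_{y,r}\Sigma$. Applying \eqref{eq:Weak} to a bump function in this ball gives $t^m\leqslant C(t^{-2}\delta+t^{-1}\sqrt\delta)$. Consequently
\begin{equation}\label{eq:NoHoles}
\dist(x,\Sigma^\circ)\leqslant C\delta^{\frac1{2m+2}}\,r\qquad\text{for }x\in P(y,r)\cap B(y,r).
\end{equation}

We use Reifenberg's theorem \cite{Rei60} in the following form; see \cite[Theorem 1.1]{DT12}. There is $\eta(m,N)>0$ with this property. Let $Y\subset\R^N$ be a closed set containing $0$. Suppose that for all $y\in Y$ and $0<r\leqslant10$ there is an $m$-plane $P\ni y$ such that $Y\cap B(y,r)$ lies within $\eta r$ of $P$, and $P\cap B(y,r)$ lies within $\eta r$ of $Y$. Then there are a plane $P_0\ni0$ and a homeomorphism $\Theta$ of $\R^N$ such that
\[
|\Theta(x)-x|\leqslant\tfrac1{10},\qquad Y\cap B(0,1)=\Theta(P_0)\cap B(0,1).
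\]

Fix $y\in\Sigma^\circ$. By (b) and \eqref{eq:NoHoles}, this theorem applies to every rescaling of $\Sigma^\circ$ about $y$, once $\delta_*$ is small. Taking $\Theta(P_0\cap B(0,1/2))$ and scaling back, we obtain open $m$-cells $U_r$ with
\[
\Sigma^\circ\cap B(y,r/4)\subset U_r\subset\Sigma^\circ\cap B(y,r).
\]
Thus $\Sigma^\circ$ is the increasing union of the cells $U_{4^j}$. By Brown's theorem \cite{Bro61}, an increasing union of open $m$-cells is homeomorphic to $\R^m$. So $\Sigma$, its one-point compactification, is homeomorphic to $\bS^m$. This proves (c).

\subsection{The conformal volume}

The constant density on $\Phi\Sigma$ gives $F_\lambda(\Sigma)\geqslant\frac1m\log|\Phi\Sigma|-\log2$. Hence $\log(V_c(\Sigma)/\omega_m)\leqslant m\delta+C$, which proves (a) when $\delta\geqslant\delta_*$.

Let $\delta\leqslant\delta_*$. Every M\"obius map is, up to an isometry of $\bS^N$, of the form $\Phi_{x,r}$ with $x\in\R^N$. So we must show that $v(x,r)\leqslant1+C\delta$. Let $y\in\Sigma^\circ$ be a point nearest to $x$, and let $t=|x-y|$.

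Suppose $t\geqslant10r$. Every $X\in\Sigma^\circ$ satisfies $t^2+|X-y|^2\leqslant5|X-x|^2$, and so
\[
\frac{2r}{r^2+|X-x|^2}\leqslant\frac12\cdot\frac{2t}{t^2+|X-y|^2}.
\]
Therefore $v(x,r)\leqslant2^{-m}v(y,t)\leqslant1$.

Suppose $t<10r$. Let $x_0$ be the projection of $x$ onto $P=P(y,r)$, and put $\xi=|x-x_0|/r\leqslant10$. By \eqref{eq:Quasi} and \eqref{eq:Weak}, $E_{x_0,r}(P)\leqslant C\delta$ and $v(x_0,r)$ is close to $1$. We have
\[
v(x,r)=\int_{\Phi_{x_0,r}\Sigma}f\,dA,
\]
where $f$ is the $m$-th power of the conformal factor of $\Phi_{x,r}\circ\Phi_{x_0,r}^{-1}$. This function satisfies $\|f\|_{C^2}\leqslant C$ and $|\nabla f|\leqslant C\xi$. Its mean over the great sphere $\Phi_{x_0,r}P$ is $(1+\xi^2)^{-m/2}\leqslant1-c\xi^2$. By \eqref{eq:Weak},
\[
v(x,r)\leqslant1-c\xi^2+C\xi\sqrt\delta+C\delta\leqslant1+C'\delta .
\]
This proves (a) and completes the proof of Theorem \ref{thmSphere}. \qed

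\subsection{Optimality of the rate}\label{subsec-Rate}

Let $Y:S_0\to\R^k$ be a nonzero spherical harmonic of degree two, and let $\Sigma_t$ be the graph $z=tY(\omega)$. Then
\[
|\Sigma_t|=\int\varpi^{-m}J^{-1}d\sigma=1+\frac{m+2}2\,t^2\|Y\|_2^2+O(t^4).
\]
Hence $\log(V_c(\Sigma_t)/\omega_m)\geqslant ct^2$ for small $t$.

On the other hand, the right side of \eqref{eq:Chord} is at least $|\omega_1-\omega_2|^2$. A density $\rho$ on $\Sigma_t$ projects to the density $\rho_0=\rho\,\varpi^{-m}J^{-1}$ on $S_0$, and
\[
D_\rho\geqslant(\min J)^{1/m}D_{\rho_0}.
\]
So $\delta_\lambda(\Sigma_t)\leqslant-\frac1m\log\min J\leqslant Ct^2$. Thus $\delta$ cannot be replaced in \eqref{eq:ConfVol} by any function that is $o(\delta)$ as $\delta\to0$.

\appendix

\section{Proof of Lemma \ref{lem:Gap}}\label{apd-Gap}

Let $Z_l$ be the zonal polynomial of degree $l$ on $\bS^m$, normalized by $Z_l(1)=1$. Then $|Z_l|\leqslant1$ and $Z_l'(1)=l(l+m-1)/m$. Write $u=\sum u_l$ in spherical harmonics, and put $t=\omega\cdot\omega'$, so that $|\omega-\omega'|^2=2(1-t)$. The Funk--Hecke formula gives
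\[
Q(u)=\sum_{l\geqslant0}Q_l\|u_l\|_2^2,\qquad
Q_l=Z_l'(1)-\iint\frac{1-Z_l(t)}{1-t}\,d\pi_\lambda .
\]
Clearly $Q_0=Q_1=0$.

For $l\geqslant2$, the derivative $Z_l'$ is a nonconstant multiple of a zonal polynomial on $\bS^{m+2}$. Hence $Z_l'\leqslant Z_l'(1)$ on $[-1,1]$, with equality at only finitely many points. It follows that $1-Z_l(t)<Z_l'(1)(1-t)$ for $t<1$, and so $Q_l>0$.

Finally, the functions $(1-Z_l(t))/(Z_l'(1)(1-t))$ take values in $[0,1]$ and tend to zero for each $t<1$. Since $\pi_\lambda$ gives no mass to the diagonal, dominated convergence shows that $Q_l/Z_l'(1)\to1$. Therefore $Q_l\geqslant c\,(1+l(l+m-1))$ for all $l\geqslant2$, which proves the lemma. \qed

\end{document}
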